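\documentclass[11pt,twoside]{article}

\usepackage{amsfonts,amsmath,amssymb}
\usepackage{latexsym}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}[1][Proof]{\par\noindent{\it #1.}\ }{\hfill$\Box$\par\medskip}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\Qab{\mathbb{Q}^{\rm ab}}
\def\E{\mathbb{E}\,}
\def\P{\mathbb{P}}
\def\O{\mathcal{O}}
\def\a{\alpha}
\def\d{\delta}
\def\eps{\varepsilon}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\ov{\overline}
\def\Inf{{\rm Inf}}

\begin{document}

\title{The smallest limit point of heights\\ in abelian extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $h$ be the Weil height and let $\kappa=\frac12\log\frac{1+\sqrt5}{2}$. Amoroso and Dvornicich showed that the positive values of $h$ on $\Qab$ stay away from zero. We prove that for every $c<\kappa$ the field $\Qab$ contains, up to multiplication by roots of unity, only finitely many numbers of height at most $c$, and that $\kappa$ is the smallest limit point of $h(\Qab)$. The main tool is a dichotomy for multiplication by an element of a cyclotomic field: either its matrix has almost as many non--zero minors as possible, or the element is a rational function of small degree in a root of unity.
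\end{abstract}

\section{Introduction}

Let $\Qab$ be the maximal abelian extension of $\Q$, let $\mu$ be the group of all roots of unity, and let $h$ be the absolute logarithmic Weil height. Put
$$
\theta=\frac{1+\sqrt5}{2}\,,\qquad \kappa=\frac12\log\theta=0.2406\ldots
$$
A theorem of Schinzel \cite[Theorem 2]{Schinzel} on totally real and CM fields gives
\begin{equation}\label{f:Schinzel}
h(\a)\ge\kappa\qquad\mbox{for all non--zero } \a\in\Qab \mbox{ with } |\a|\neq1\,.
\end{equation}
On the unit circle smaller values occur. Amoroso and Dvornicich \cite{AD} proved that every non--zero $\a\in\Qab\setminus\mu$ satisfies
$$
h(\a)\ge\frac{\log5}{12}=0.1341\ldots,
$$
and they found an element of the $21$st cyclotomic field of height $(\log7)/12=0.1621\ldots$ Ishak, Mossinghoff, Pinner and Wiles \cite{IMPW} raised the lower bound to $0.155097$. Very recently Okazaki \cite{Okazaki} closed the remaining gap and showed that the least positive height in $\Qab$ is
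$$
\frac{\log 7}{12}\,.
$$

This leaves the question of how the set $h(\Qab)$ continues. Does it begin with isolated points, and if so, where does it first accumulate? Since multiplication by a root of unity preserves the height, one may also ask up to which height $\Qab$ has the Northcott property modulo $\mu$. For Pisot numbers the first limit point is $\theta$, by a classical theorem of Dufresnoy and Pisot \cite{DP}. In $\Qab$ there are strong structure and finiteness theorems for algebraic {\it integers} all of whose conjugates are bounded, see \cite{Loxton}, \cite{SZ}, \cite{BDKM}. They do not apply here, because an element of $\Qab\setminus\mu$ of modulus one is never an integer. The arguments of \cite{AD}, \cite{IMPW}, \cite{Okazaki} use congruences modulo a few fixed primes, and the bounds they give do not improve as the conductor grows. We are not aware of an earlier finiteness theorem for any height above $(\log7)/12$.

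We answer both questions.

\begin{theorem}\label{t:main}
For every $c<\kappa$ there is a finite set $\mathcal F\subset\Qab$ such that each $\a\in\Qab$ with $h(\a)\le c$ belongs to $\mu\cdot\mathcal F$. Moreover, $\kappa$ is a limit point of $h(\Qab)$, both from below and from above.
\end{theorem}

Thus the positive elements of $h(\Qab)$ below $\kappa$ form an infinite sequence
$$
h_1<h_2<h_3<\dots\longrightarrow\kappa\,,
$$
and each $h_j$ is attained by finitely many classes modulo $\mu$. In particular, the minimum $h_1=(\log7)/12$ is isolated, and Schinzel's bound \eqref{f:Schinzel} holds on the unit circle too, up to an arbitrarily small loss and finitely many exceptional classes.

The proof works with one large prime power dividing the conductor of $\a$. It gives an extension $k(\xi)/k$ of large degree $n$, generated by a root of unity $\xi$, and we study the linear relations over $k$ among the numbers $\xi^a$ and $\a\xi^a$. The space of relations has height at most about $n(h(\a)+\frac12\log2)$. If these numbers contain nearly $4^n$ bases, then the product formula forces $h(\a)\ge\frac12\log2-o(1)$, which is more than we need. The main step, Theorem \ref{t:dichotomy} with Corollary \ref{c:degree}, shows that otherwise $\a$ is a rational function of degree $o(n)$ in a suitable root of unity. In that case the constant $\kappa$ comes from Schinzel's inequality for polynomials. The main step rests on Friedgut's junta theorem \cite{Friedgut}. The use of influences to study the rank of a random subfamily of a symmetric family of vectors is known from the theory of erasure codes, see \cite{KKMPSU}.

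\section{Definitions and preliminaries}

We write $\zeta_m=e^{2\pi i/m}$, $\Phi_m$ for its minimal polynomial and $\varphi(m)$ for its degree. Logarithms are natural, and $\|x\|$ is the distance from a real number $x$ to $\Z$. For a place $v$ of a number field $k$, the absolute value $|\cdot|_v$ extends the usual one on $\Q_v$, and $d_v=[k_v:\Q_v]/[k:\Q]$. The product formula reads $\sum_vd_v\log|x|_v=0$ for $x\in k^*$, and the weights of the infinite places add up to one. In a cyclotomic field complex conjugation commutes with every embedding, so $|\a|=1$ implies that all conjugates of $\a$ have modulus one.

Let $X$ be a finite set. For $I\subseteq X$ we regard $k^I$ as a coordinate subspace of $k^X$. If $V\subseteq k^X$ is a subspace and $y$ is the vector of maximal minors of a basis of $V$, that is, its Pl\"ucker vector, then the height of $V$ is
$$
h_2(V)=\sum_vd_v\log\|y\|_v\,,
$$
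with the Euclidean norm at the infinite places and the maximum norm at the finite ones, see \cite{Schmidt} or \cite[Section 2.8]{BG}. Up to signs, order and a common factor, the kernel of a matrix and its row space have the same Pl\"ucker coordinates. Hence they have the same height.

\begin{lemma}\label{l:subspace}
Let $V\subseteq k^X$ be a subspace with exactly $B$ non--zero Pl\"ucker coordinates. Then $h_2(V)\ge\frac12\log B$, and $h_2(V)\ge h_2(V\cap k^I)$ for every $I\subseteq X$.
\end{lemma}
\begin{proof}
Let $y_1,\dots,y_B$ be the non--zero coordinates. At a finite place $\|y\|_v$ is at least the geometric mean of the $|y_i|_v$, and at an infinite place it is at least $\sqrt B$ times this mean. The first inequality follows from the product formula.

Put $V'=V\cap k^I$. There is a set $J\subseteq X\setminus I$ of size $\dim V-\dim V'$ such that $V$ projects onto $k^J$. Complete a basis of $V'$ by vectors of $V$ that project to the standard basis of $k^J$. For $J'\subseteq I$ the minor of this basis on the columns $J\cup J'$ equals, up to sign, the minor of the basis of $V'$ on the columns $J'$. So the Pl\"ucker coordinates of $V'$ occur among those of $V$.
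\end{proof}

Let $K=k(\xi)$ be a field extension of degree $n$ with $\xi^N\in k^*$, and let $\a\in K$. Put $G=\Z/N\Z$, represented by $0,\dots,N-1$, and $X=G\times\{0,1\}$. Define the $k$--linear map
$$
\pi:k^X\to K,\qquad \pi(e_{(a,j)})=\xi^a\a^j\,,
$$
where the $e_{(a,j)}$ form the standard basis. We call $C=\ker\pi$ the {\it space of relations} of $\a$. It consists of the pairs $(U_0,U_1)$ of polynomials in $k[T]$ of degree less than $N$ with $U_0(\xi)+\a U_1(\xi)=0$. A set $A\subseteq X$ is a {\it basis} if $\pi$ maps $k^A$ isomorphically onto $K$. The number $B(\a)$ of bases is the number of non--zero Pl\"ucker coordinates of $C$.

We say that $(k,K,\xi)$ is {\it admissible of order $N$} if $k=\Q(\zeta_m)$ for some $m\ge1$, $\xi\in\mu$, $K=k(\xi)$, $N>1$ is a prime power, and one of the following holds:
\begin{itemize}
\item[(a)] $N$ is prime, $\xi$ has order $N$, and $n=N-1$;
\item[(b)] $\xi^N\in k$ and $n=N$.
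\end{itemize}
In both cases $1,\xi,\dots,\xi^{n-1}$ is a basis of the ring of integers $\O_K$ over $\O_k$.

\begin{lemma}\label{l:upper}
If $(k,K,\xi)$ is admissible of order $N$ and $\a\in K$, then
\begin{equation}\label{f:upper}
h_2(C)\le n\Big(h(\a)+\frac12\log2\Big)+\frac12\log N\,.
\end{equation}
\end{lemma}
\begin{proof}
Let $M$ be the $n\times2N$ matrix of $\pi$ in the basis $1,\xi,\dots,\xi^{n-1}$, and let $y$ be the vector of its maximal minors. Fix a place $v$ of $k$, and let $\xi_i,\a_i$, $1\le i\le n$, be the images of $\xi,\a$ under the $k$--embeddings of $K$ into $\ov{k_v}$. Put $H_v=\prod_i\max(1,|\a_i|_v)$, so that $\sum_vd_v\log H_v=nh(\a)$.

All the numbers $\xi^a\a^j$ lie in the fractional ideal $\O_K+\a\O_K$. Therefore every coordinate of $y$ lies in the relative norm of this ideal, and $\|y\|_v\le H_v$ for finite $v$.

Let $v$ be infinite. Consider the $n\times N$ matrix $\Xi=(\xi_i^a)$, the square matrix $\Xi_0$ formed by its first $n$ columns, and $D={\rm diag}(\a_i)$. Then $\Xi_0M=(\Xi\mid D\Xi)$. For $i\ne j$ the ratio $\xi_i/\xi_j$ is a non--trivial $N$th root of unity, so $\Xi\Xi^*=N\cdot{\rm Id}$. Further, $|\det\Xi_0|^2$ equals $N^{n-1}$ in case (a) and $N^n$ in case (b). By the Cauchy--Binet formula,
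$$
\|y\|_v^2=\frac{N^n}{|\det\Xi_0|^2}\prod_i(1+|\a_i|_v^2)\le N2^nH_v^2\,.
$$
Summing over $v$ gives \eqref{f:upper}.
\end{proof}

\section{The case of rational functions of small degree}

Let $k$ be a cyclotomic field and let $f,g\in k[T]$ be non--zero polynomials such that
\begin{equation}\label{f:unimodular}
f(T)\ov f(1/T)=g(T)\ov g(1/T)\,.
\end{equation}
Then $|f|=|g|$ on the unit circle at every infinite place. For infinite $v$ let $M_v$ be the common Mahler measure of $f$ and $g$. For finite $v$ let $M_v$ be the largest absolute value of a coefficient of $f$ or $g$. Put
$$
\widehat h(f,g)=\sum_vd_v\log M_v\,.
$$
The following lemma is essentially contained in \cite[Theorem 2]{Schinzel}. We deduce it from \eqref{f:Schinzel} by the method of that paper.

\begin{lemma}\label{l:Schinzel}
If $f/g$ is not of the form $cT^j$ with $c\in k$ and $j\in\Z$, then $\widehat h(f,g)\ge\kappa$.
\end{lemma}
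\begin{proof}
Dividing $f$ and $g$ by powers of $T$ changes neither \eqref{f:unimodular} nor $M_v$, so we may assume that $f(0)g(0)\ne0$. Put $c=f(0)/g(0)$. At every place $\max(|f(0)|_v,|g(0)|_v)\le M_v$, hence $\widehat h(f,g)\ge h(c)$. If $|c|\ne1$, the lemma follows from \eqref{f:Schinzel}.

Let $|c|=1$, and let $aT^j$, $j\ge1$, be the lowest term of the non--zero polynomial $f-cg$. The number $ag(0)$ is a coefficient of $g(0)f-f(0)g$, so
$$
|ag(0)^3|_v\le M_v^4\qquad\mbox{for finite } v\,.
$$
At an infinite place let $p$ be a complex polynomial without zeros in the open unit disc such that $|p|=|f|$ on the unit circle. Then $|p(0)|=M_v$, and $f/p=\sum f_iT^i$ and $g/p=\sum g_iT^i$ are finite Blaschke products with $|f_0|=|g_0|=:b$. Wiener's inequality for functions bounded by one in the disc gives $|f_j|,|g_j|\le1-b^2$. Since $a/p(0)=f_j-cg_j$, we obtain
$$
|ag(0)^3|_v\le2b^3(1-b^2)M_v^4\le\frac45\Big(\frac35\Big)^{3/2}M_v^4<\theta^{-2}M_v^4\,,
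$$
the two constants being $0.3718\ldots$ and $0.3819\ldots$ The product formula now yields $4\widehat h(f,g)\ge2\log\theta=4\kappa$.
\end{proof}

We need to pass from $f/g$ to its value at $\xi$, with no control on the coefficients or on the field $k$. The space of relations allows us to do this.

\begin{proposition}\label{p:rational}
Let $(k,K,\xi)$ be admissible of order $N$. Let $\a=f(\xi)/g(\xi)$, where $f,g\in k[T]$ have degree at most $r<n/2$, and suppose that $|\a|=1$. Then either $\a\in\xi^jk$ for some $j\in\Z$, or
\begin{equation}\label{f:rational}
h(\a)\ge\kappa-\frac{2r}{n}-\frac{\log N}{2n}\,.
\end{equation}
\end{proposition}
\begin{proof}
We may assume that $f$ and $g$ are coprime, that $r$ is the larger of their degrees, and that $f/g$ is not a monomial. The difference of the two sides of \eqref{f:unimodular}, multiplied by $T^r$, is a polynomial over $k$ of degree at most $2r<n$ which vanishes at $\xi$. So \eqref{f:unimodular} holds.

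Let $V$ be the space of all $(U_0,U_1)\in C$ with $\deg U_0,\deg U_1<n-r$. It is the intersection of $C$ with a coordinate subspace. For such a pair the polynomial $U_0g+U_1f$ has degree less than $n$ and vanishes at $\xi$, so it is zero. As $f$ and $g$ are coprime, $V$ has the basis
$$
T^a(-f,g),\qquad 0\le a<\ell:=n-2r\,.
$$
Let $y$ be its Pl\"ucker vector. At a finite place, scale $(f,g)$ so that $M_v=1$. The reduction of the pair is then non--zero, and its shifts are linearly independent over the residue field. Therefore $\|y\|_v=M_v^\ell$.

At an infinite place $\|y\|_v$ is the product of the distances from each basis vector to the span of the preceding ones. By the Parseval formula, the square of such a distance has the form $\int|R|^2(|f|^2+|g|^2)$, where $R$ is a monic polynomial and the integral is the mean over the unit circle. Jensen's inequality and the bound $\int\log|R|\ge0$ give, as in Szeg\H{o}'s theorem,
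$$
\int|R|^2(|f|^2+|g|^2)\ge\exp\int\log\big(2|R|^2|f|^2\big)\ge2M_v^2\,.
$$
Hence, by Lemmas \ref{l:subspace} and \ref{l:Schinzel},
$$
h_2(C)\ge h_2(V)\ge\ell\Big(\widehat h(f,g)+\frac12\log2\Big)\ge(n-2r)\Big(\kappa+\frac12\log2\Big)\,.
$$
Comparing this with \eqref{f:upper} and using $\kappa+\frac12\log2<1$, we get \eqref{f:rational}.
\end{proof}

\section{The case of arbitrary elements}

In this section we show that an element with few bases is a rational function of small degree. Three general lemmas come first.

Given a finite set $X$ and $t\in[0,1]$, let $A_t$ be the random subset of $X$ that contains each element independently with probability $t$. For a function $f$ on the subsets of $X$, with values in any set, the {\it influence} of $e\in X$ is
$$
\Inf_e(f)=\P\big(f(A_t\cup\{e\})\ne f(A_t\setminus\{e\})\big)\,.
$$
The first lemma is Friedgut's theorem \cite{Friedgut}. We repeat its short proof to show that the number of values of $f$ plays no role.

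\begin{lemma}\label{l:junta}
For all $\Lambda,\eta>0$ there is $j(\Lambda,\eta)$ with the following property. If $t\in[1/4,1/2]$ and $\sum_e\Inf_e(f)\le\Lambda$, then there is $J\subseteq X$ with $|J|\le j(\Lambda,\eta)$ such that
$$
\P\big(f(A)\ne f(A')\big)\le\eta
$$
whenever $A=A_t$ and $A'$ is obtained from $A$ by resampling a fixed set of coordinates disjoint from $J$.
\end{lemma}
\begin{proof}
Put $J=\{e:\Inf_e(f)\ge\tau\}$, so that $|J|\le\Lambda/\tau$. Attach independent uniform signs $\chi$ to the values of $f$, and expand $g=\chi\circ f$ in the orthonormal $t$--biased Fourier basis. Then
$$
\P\big(f(A)\ne f(A')\big)=\mathbb E_\chi\big(1-\E g(A)g(A')\big)\le\mathbb E_\chi\sum_{Z\not\subseteq J}\widehat g(Z)^2\,.
$$
Fix $\chi$, and let $g_e$ be the part of the expansion formed by the sets $Z\ni e$. We have $\|g_e\|_2^2\le\Inf_e(f)$, so the sets with $|Z|>d$ contribute at most $\Lambda/d$. Also $|g_e|\le2$, and $g_e$ vanishes outside an event of probability $\Inf_e(f)$. By the hypercontractive inequality \cite[Chapter 10]{ODonnell} there is an absolute constant $b$ such that for $t\in[1/4,1/2]$
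$$
\sum_{Z\ni e,\ |Z|\le d}\widehat g(Z)^2\le b^d\|g_e\|_{4/3}^2\le4b^d\,\Inf_e(f)^{3/2}\,.
$$
Summing over $e\notin J$, we bound the probability by $\Lambda/d+4b^d\tau^{1/2}\Lambda$. It remains to choose $d$ large and then $\tau$ small.
\end{proof}

We call a partition of a finite abelian group {\it $L$--local} if there is a set of size at most $L$ such that every cell lies in a translate of this set. The next construction is the random partition of \cite{CKR}.

\begin{lemma}\label{l:partition}
For all $s\ge1$ and $\eta>0$ there is $L(s,\eta)\ge s$ with the following property. For every subset $S$ of a finite abelian group $G$ with $|S|\le s$ there is a random $L(s,\eta)$--local partition of $G$ such that each translate $x+S$ lies in a single cell with probability at least $1-\eta$.
\end{lemma}
\begin{proof}
Replace $S$ by $S\cup(-S)\cup\{0\}$. The iterated sumsets satisfy $|jS|\le(j+1)^{2s+1}$, so $|(j+2)S|\le(1+\eta)|jS|$ for some $j$ bounded in terms of $s$ and $\eta$. Order $G$ uniformly at random, and assign to $a\in G$ the first element of $a+(j+1)S$. Let the cells be the fibres of this map. Each of them lies in a translate of $(j+1)S$. With probability at least $1-\eta$ the first element of $x+(j+2)S$ belongs to $x+jS$, and then it is assigned to every $a\in x+S$.
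\end{proof}

For subspaces $Y,W$ put $\dim(Y|W)=\dim(Y+W)-\dim W$. The third lemma is the only place in the proof of Theorem \ref{t:dichotomy} where we use that $K$ is a field. It belongs to the circle of results on almost invariant subspaces \cite{KP}, \cite{PR}. The proof minimizes a submodular function, as in Hamidoune's isoperimetric method \cite{Hamidoune}.

\begin{lemma}\label{l:invariant}
Let $K=k(\xi)$ be a field extension of degree $n$, where $\xi\neq0$. Let $Y,W$ be independent random $k$--subspaces of $K$, each taking finitely many values, whose distributions are invariant under multiplication by $\xi$. Then for every integer $m\ge1$
$$
\min\big(\E\dim Y,\ n-\E\dim W\big)\le\frac nm+m\,\E\dim(Y|W)\,.
$$
\end{lemma}
\begin{proof}
For a subspace $Z\subseteq K$ put
$$
\rho(Z)=\E\dim(Y|Z)+\E\dim(Z|W)\,.
$$
Since $\dim(Y\cap Z)$ is supermodular in $Z$ and $\dim(Z+W)$ is submodular, we have $\rho(Z+Z')+\rho(Z\cap Z')\le\rho(Z)+\rho(Z')$. The function $\rho$ takes finitely many values, and a sum of two minimizers is a minimizer. So there is a unique largest minimizer. As $\rho(\xi Z)=\rho(Z)$, it is invariant under $\xi$, and hence equals $0$ or $K$. Thus the minimum of $\rho$ is the left--hand side of the required inequality.

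Let $Y_1,Y_2,\dots$ be independent copies of $Y$. The numbers $\E\dim(Y_{i+1}|Y_1+\dots+Y_i)$ are non--increasing in $i$ and their sum is at most $n$. Therefore the expectation of $\rho(Y_1+\dots+Y_m)$ is at most $n/m+m\,\E\dim(Y|W)$.
\end{proof}

We now return to the notation $G,X,\pi,C,B(\a)$ of Section 2. For $F\subseteq G$ write $F^+=F\times\{0,1\}$.

\begin{theorem}\label{t:dichotomy}
For every $\eps\in(0,1)$ there is $L_*$ with the following property. Let $K=k(\xi)$ be a field extension of degree $n\ge N-1$, where $\xi^N\in k^*$ and $N\ge L_*$, and let $\a\in K$. Then at least one of the following holds:
\begin{itemize}
\item[\rm(i)] $B(\a)\ge4^{(1-\eps)N}$;
\item[\rm(ii)] there is $S\subseteq G$ with $|S|\le L_*$ such that $C\cap k^{I^+}\ne0$ for every $I\subseteq G$ satisfying $|\{x\in G:x+S\subseteq I\}|\ge\eps N$.
\end{itemize}
\end{theorem}
\begin{proof}
Choose $\d\in(0,1/12)$ with $H(6\d)\le\eps/2$, where $H$ is the binary entropy function. Then choose $\eta>0$ with
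\begin{equation}\label{f:eta}
11\sqrt\eta<\eps\d/2\,,
\end{equation}
and put $\gamma=\d\eta/12$. We may assume that $N\ge\max(1/\d,1/\eps)$. For $A\subseteq X$ let
$$
W(A)=\pi(k^A),\qquad C(A)=C\cap k^A,\qquad\nu(t)=\E\dim C(A_t)\,.
$$
Adding one element to $A$ raises $\dim C(A)$ by at most one, so $0\le\nu'(t)\le2N$.

\medskip
\noindent{\it Step 1. Few relations give many bases.}
Suppose that $\nu(1/2-\d)\le\d N$. Then $\nu(1/2)\le3\d N$. Since $\dim W(A)=|A|-\dim C(A)$ and $n\le N$, we also have $n-\E\dim W(A_{1/2})\le3\d N$. Any set $A$ can be turned into a basis by deleting $\dim C(A)$ elements and adding $n-\dim W(A)$ others. By Markov's inequality, at least half of the $4^N$ subsets of $X$ are within Hamming distance $12\d N$ of a basis. A ball of this radius has at most $4^{H(6\d)N}$ points, so
$$
B(\a)\ge\frac12\,4^{(1-\eps/2)N}\ge4^{(1-\eps)N}\,.
$$
From now on we assume that $\nu(1/2-\d)>\d N$, and we prove (ii).

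\medskip
\noindent{\it Step 2. The choice of a partition and of a density.}
For $F\subseteq G$ let $P_F(A)$ be the projection of $C(A)$ to $k^{F^+}$. This space increases with $A$, and its dimension is at most $2|F|$. The two parts of a relation, inside and outside $F^+$, have opposite images under $\pi$. Hence
\begin{equation}\label{f:outside}
\pi(P_F(A))\subseteq W(A\setminus F^+)\,.
\end{equation}
Multiplication by $\xi$ lifts to the monomial automorphism of $k^X$ that sends $e_{(a,j)}$ to $e_{(a+1,j)}$ for $a<N-1$ and $e_{(N-1,j)}$ to $\xi^Ne_{(0,j)}$. It carries $P_F(A)$ to $P_{F+1}(A+1)$, and $W(A+1)=\xi W(A)$. In particular, the distribution of $W(A_t)$ is invariant under multiplication by $\xi$.

For a partition $\Pi$ of $G$ put
$$
\Psi(\Pi,t)=\frac1N\sum_{F\in\Pi}\E\dim P_F(A_t)\in[0,2]\,,
$$
and let $\psi_L(t)$ be the minimum of $\Psi(\Pi,t)$ over all $L$--local partitions. It is non--increasing in $L$ and non--decreasing in $t$. Using the functions from Lemmas \ref{l:junta} and \ref{l:partition}, define $L_0=1$ and
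$$
\Lambda_i=\frac{2^{L_i+1}L_i}{\gamma},\qquad L_{i+1}=L\big(L_i+2^{L_i}j(\Lambda_i,\eta),\,\eta\big),\qquad t_i=\frac12-\d-i\gamma\,.
$$
The sequence $\psi_{L_i}(t_i)$ lies in $[0,2]$, so for some $i\le2/\eta$
$$
\psi_{L_{i+1}}(t_{i+1})\ge\psi_{L_i}(t_i)-\eta\,.
$$
Fix such an $i$, and note that $L_i$ is bounded in terms of $\eps$ alone. Let $\Pi$ be a partition attaining $\psi_{L_i}(t_i)$. Choose $S$ with $|S|\le L_i$ and elements $x_F\in G$ such that $F\subseteq x_F+S$ for all $F\in\Pi$. We will show that $S$ satisfies (ii).

The polynomial $\sum_{F\subseteq S}\E\dim P_F(A_t)$ takes values between $0$ and $2^{L_i+1}L_i$. So at some $t\in[t_{i+1},t_i]$ its derivative is at most $\Lambda_i$. We fix this $t$ for the rest of the proof. It satisfies $1/2-5\d/4\le t\le1/2-\d$. Since $C(A)\subseteq\bigoplus_{F\in\Pi}P_F(A)$, we have
\begin{equation}\label{f:Psi_large}
\Psi(\Pi,t)\ge\nu(t)/N\ge\d/2\,.
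\end{equation}
Moreover, by monotonicity in $t$,
\begin{equation}\label{f:minimal}
\Psi(\Pi',t)\ge\Psi(\Pi,t)-\eta\qquad\mbox{for every $L_{i+1}$--local partition }\Pi'\,.
\end{equation}

\medskip
\noindent{\it Step 3. A coarser partition.}
If $P_F(A\cup\{e\})\ne P_F(A\setminus\{e\})$, then the first space has larger dimension. So for every $F\subseteq S$
$$
\sum_e\Inf_e(P_F)\le\sum_e\E\big(\dim P_F(A_t\cup\{e\})-\dim P_F(A_t\setminus\{e\})\big)=\frac{d}{dt}\,\E\dim P_F(A_t)\le\Lambda_i\,.
$$
Apply Lemma \ref{l:junta} to each of these functions. Let $S_1\subseteq G$ be the union of $S$ and of the projections to $G$ of the resulting sets $J$. Then $|S_1|\le L_i+2^{L_i}j(\Lambda_i,\eta)$. By translation, for each $F\in\Pi$, resampling coordinates outside $(x_F+S_1)^+$ changes $P_F(A_t)$ with probability at most $\eta$.

Given a partition $\Pi'$, call a cell $F\in\Pi$ {\it good} if $x_F+S_1$ lies in a single cell of $\Pi'$, and {\it bad} otherwise. By Lemma \ref{l:partition} and averaging, we can fix an $L_{i+1}$--local partition $\Pi'$ for which the union $\Omega$ of the bad cells has size at most $\eta N$. For $D\in\Pi'$ put
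$$
\widetilde P_D(A)=k^{(D\cap\Omega)^+}\oplus\bigoplus_{F\subseteq D,\ F\ {\rm good}}P_F(A)\,.
$$
Then $P_D(A)\subseteq\widetilde P_D(A)$, and \eqref{f:minimal} gives
\begin{equation}\label{f:tilde}
\sum_{D\in\Pi'}\E\big(\dim\widetilde P_D(A_t)-\dim P_D(A_t)\big)\le N\big(\Psi(\Pi,t)+2\eta-\Psi(\Pi',t)\big)\le3\eta N\,.
\end{equation}

\medskip
\noindent{\it Step 4. The spaces $P_F$ have a small image.}
Put
$$
Y(A)=\sum_{F\in\Pi}\pi(P_F(A))\subseteq K\,.
$$
Let $A,A'$ be independent copies of $A_t$. We claim that
\begin{equation}\label{f:two_copies}
\E\dim\big(Y(A')\,|\,W(A)\big)\le5\eta N\,.
\end{equation}
For $D\in\Pi'$ let $A^D=(A'\cap D^+)\cup(A\setminus D^+)$. This set is again distributed as $A_t$, and \eqref{f:outside} shows that $\pi(P_D(A^D))\subseteq W(A)$. Hence, by \eqref{f:tilde}, the space
$$
\widetilde Y=\sum_{D\in\Pi'}\pi\big(\widetilde P_D(A^D)\big)
$$
satisfies $\E\dim(\widetilde Y|W(A))\le3\eta N$. If $F$ is bad, then $\pi(P_F(A'))\subseteq\pi(k^{\Omega^+})\subseteq\widetilde Y$. If $F\subseteq D$ is good, then $A^D$ arises from $A'$ by resampling coordinates outside $(x_F+S_1)^+$. So with probability at least $1-\eta$ we have $P_F(A')=P_F(A^D)$, and again $\pi(P_F(A'))\subseteq\widetilde Y$. It follows that
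$$
\E\dim(Y(A')|\widetilde Y)\le\sum_{F\in\Pi}2|F|\eta=2\eta N\,,
$$
which proves \eqref{f:two_copies}.

Now apply Lemma \ref{l:invariant} to $W=W(A)$ and $Y=\xi^gY(A')$, where $g$ is uniform in $\{0,\dots,N-1\}$ and independent of $A,A'$. The factor $\xi^g$ does not affect \eqref{f:two_copies}, because the distribution of $W$ is invariant. Taking $m=\lceil\eta^{-1/2}\rceil$, we get
$$
\min\big(\E\dim Y(A_t),\ n-\E\dim W(A_t)\big)\le11\sqrt\eta\,N\,.
$$
But $n-\E\dim W(A_t)\ge N-1-2tN\ge\d N>11\sqrt\eta\,N$. Therefore
\begin{equation}\label{f:Y_small}
\E\dim Y(A_t)\le11\sqrt\eta\,N\,.
\end{equation}

\medskip
\noindent{\it Step 5. Conclusion.}
Let $I$ be as in (ii), and let $g\in G$ be uniform and independent of $A_t$. Each cell $F\in\Pi$ lies in $I+g$ with probability at least $\eps$. By \eqref{f:Psi_large}, \eqref{f:eta} and \eqref{f:Y_small},
$$
\E\sum_{F\in\Pi,\ F\subseteq I+g}\dim P_F(A_t)\ge\frac{\eps\d N}{2}>\E\dim Y(A_t)\,.
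$$
So for some $g$ and $A$ the direct sum of the spaces $P_F(A)$ with $F\subseteq I+g$ has larger dimension than $Y(A)$. The map $\pi$ sends this sum into $Y(A)$, and so is not injective on it. We obtain a non--zero relation supported on $(I+g)^+$, and a translate of it is supported on $I^+$.
\end{proof}

Taking for $I$ an interval in a suitable dilate of $G$, we obtain the statement that we need.

\begin{corollary}\label{c:degree}
For every $\eps\in(0,1/4)$ there is $q_0$ with the following property. Let $(k,K,\xi)$ be admissible of order $N>q_0$, and let $\a\in K$ satisfy
$$
h(\a)\le\frac12\log2-2\eps\,.
$$
Then there is an admissible triple $(k',K,\xi')$ of order $N'\ge N/q_0$ such that $\a=f(\xi')/g(\xi')$ for some $f,g\in k'[T]$ of degree at most $\eps N'$.
\end{corollary}
\begin{proof}
Apply Theorem \ref{t:dichotomy} with $\eps/4$ in place of $\eps$. If (i) holds, then Lemmas \ref{l:subspace} and \ref{l:upper} give
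$$
(1-\eps/4)N\log2\le h_2(C)\le N(\log2-2\eps)+\frac12\log N\,,
$$
which is false for large $N$. So we have a set $S$ as in (ii). Take $q_0\ge\lceil4/\eps\rceil^{L_*}$. By Dirichlet's theorem there is an integer $1\le b\le q_0$ with $\|bs/N\|\le\eps/4$ for all $s\in S$. Put
$$
q=\gcd(b,N),\qquad N'=N/q,\qquad b'=b/q,\qquad I=\{a\in G:\|b'a/N'\|\le\eps/2\}\,.
$$
Since $N>b$ is a prime power, we have $N'>1$ and $\gcd(b',N)=1$. There are at least $\eps N/4$ elements $x$ with $\|b'x/N'\|\le\eps/4$, and each of them satisfies $x+S\subseteq I$. Hence there is a non--zero relation $(U_0,U_1)$ supported on $I^+$. As $I\ne G$, the numbers $\xi^a$, $a\in I$, are linearly independent over $k$ in both cases (a) and (b). Thus $U_1(\xi)\ne0$ and $\a=-U_0(\xi)/U_1(\xi)$.

Let $k'=k(\xi^{N'})$ and $\xi'=\xi^u$, where $ub'\equiv1\pmod N$. Then $K=k'(\xi')$. In case (a) we have $q=1$ and $k'=k$. In case (b) the inequalities $[k':k]\le q$ and $[K:k']\le N'$ must be equalities. So $(k',K,\xi')$ is admissible of order $N'$. Finally, for $a\in I$ we have $b'a\equiv y\pmod{N'}$ with $|y|\le\eps N'/2$, and then $\xi^a\in k'\cdot(\xi')^y$. Multiplying the numerator and the denominator by $(\xi')^{\lfloor\eps N'/2\rfloor}$ gives the required form of $\a$.
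\end{proof}

\section{Small heights in abelian extensions}

It remains to combine the two preceding sections and to exhibit numbers whose heights tend to $\kappa$.

\medskip
\begin{proof}[Proof of Theorem \ref{t:main}]
Let $0\le c<\kappa$ and put $\eps=(\kappa-c)/6$. Then $\eps<0.041$, so $c\le\frac12\log2-2\eps$. Let $\a\in\Qab$ be non--zero with $h(\a)\le c$. By \eqref{f:Schinzel} we have $|\a|=1$. By the Kronecker--Weber theorem there is a least $m$ with $\a\in\mu\cdot\Q(\zeta_m)$. After multiplying by a root of unity we may assume that $\a\in K:=\Q(\zeta_m)$. We claim that every prime power $p^e$ exactly dividing $m$ is bounded in terms of $c$.

Put $\xi=\zeta_{p^e}$, and
$$
N=\begin{cases}p&\mbox{if }e=1,\\ p^{e-1}&\mbox{if }e\ge2,\end{cases}\qquad\qquad k=\Q(\zeta_{m/N})\,.
$$
The triple $(k,K,\xi)$ is admissible of order $N\ge p^{e/2}$, of type (a) if $e=1$ and of type (b) otherwise. Suppose that $N$ is large in terms of $c$. Corollary \ref{c:degree} gives an admissible triple $(k',K,\xi')$ of large order $N'$, in which $\a$ is a rational function of $\xi'$ of degree at most $\eps N'$. Let $n'=[K:k']$, so that $n'\ge N'/2>2\eps N'$.

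The field $k'$ is a proper cyclotomic subfield of $K$, so $\a\notin\mu\cdot k'$ by the minimality of $m$. Hence Proposition \ref{p:rational} yields
$$
h(\a)\ge\kappa-4\eps-\frac{\log N'}{N'}>\kappa-6\eps=c\,,
$$
a contradiction. This proves the claim. Thus $m$ is bounded in terms of $c$, and Northcott's theorem gives the first assertion.

For the second assertion put $w=1/\theta$. For odd $m>1$ not divisible by $5$ consider
$$
\beta_m=\frac{\zeta_m-w}{1-w\zeta_m}\in\Q(\zeta_m,\sqrt5)\,.
$$
The numerator and the denominator are algebraic integers. They are coprime, since
$$
(1-w\zeta_m)+w(\zeta_m-w)=1-w^2=w
$$
is a unit. They also have the same modulus at every embedding. Therefore $h(\beta_m)$ is the logarithm of the absolute norm of $\zeta_m-w$, divided by the degree $2\varphi(m)$. The conjugate of $w$ is $-\theta$, and we have $\Phi_m(-\theta)=\theta^{\varphi(m)}\Phi_m(-w)$ and $\Phi_m(w)\Phi_m(-w)=\Phi_m(w^2)$. So
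$$
h(\beta_m)=\frac{\log|\Phi_m(w)\Phi_m(-\theta)|}{2\varphi(m)}=\kappa+\frac{\log\Phi_m(w^2)}{2\varphi(m)}\,.
$$
For a prime $p>5$,
$$
1<\Phi_p(w^2)<\frac1{1-w^2}\qquad\mbox{and}\qquad\frac13<\Phi_{3p}(w^2)=\frac{\Phi_3(w^{2p})}{\Phi_3(w^2)}<1\,.
$$
Hence, as $p\to\infty$, the numbers $h(\beta_p)>\kappa$ and $h(\beta_{3p})<\kappa$ both tend to $\kappa$.
\end{proof}

Amoroso and Dvornicich \cite{AD} applied their bound to class groups of cyclotomic fields. Their argument now works with any constant below $\kappa$.

\begin{corollary}\label{c:class}
Let $c<\kappa$ and let $m$ be large in terms of $c$. If $\mathfrak q$ is a prime ideal of $\Q(\zeta_m)$ above a prime $q\equiv1\pmod m$, then the order of $\mathfrak q$ in the class group exceeds $c\,\varphi(m)/\log q$.
\end{corollary}
\begin{proof}
Let $\mathfrak q^e=(\gamma)$ with $e\ge1$. The number $\a=\gamma/\ov\gamma$ has modulus one and generates the ideal $\mathfrak q^e\,\ov{\mathfrak q}^{\,-e}$, so $h(\a)=e\log q/\varphi(m)$. If this is at most $c$, then $\a\in\mu\cdot\mathcal F$. Then $q$ is one of the finitely many primes above which some non--zero element of $\mathcal F$ is not a unit. Since $q>m$, this is impossible for large $m$.
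\end{proof}

\section{Concluding remarks}

All constants in the proof are computable, so the set $\mathcal F$ in Theorem \ref{t:main} can in principle be found for any given $c<\kappa$. However, the iteration in Step 2 of Theorem \ref{t:dichotomy} leads to a bound of tower type for the conductor. In particular, we do not obtain the value of $h_2$.

\bigskip

Corollary \ref{c:degree} does not require $|\a|=1$, and it applies to all heights below $\frac12\log2=0.3465\ldots$ This is the limit of counting bases, since there are at most $4^N$ of them. We do not know whether the corollary holds for every bounded height. More ambitiously, one may ask for an analogue of Loxton's theorem \cite{Loxton}: is every $\a\in\Qab$ with $h(\a)\le H$ a quotient of two sums of roots of unity, with the number of terms bounded in terms of $H$?

\begin{thebibliography}{99}

\bibitem{AD} F. Amoroso, R. Dvornicich, {\it A lower bound for the height in abelian extensions,} J. Number Theory 80 (2000), 260--272.

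\bibitem{BDKM} J. Bajpai, S. Das, K. S. Kedlaya, J. Mello, {\it On the classification of small cyclotomic integers,} arXiv:2609.05853.

\bibitem{BG} E. Bombieri, W. Gubler, {\it Heights in Diophantine Geometry,} Cambridge University Press, 2006.

\bibitem{CKR} G. C\u{a}linescu, H. Karloff, Y. Rabani, {\it Approximation algorithms for the $0$--extension problem,} SIAM J. Comput. 34 (2005), 358--372.

\bibitem{DP} J. Dufresnoy, C. Pisot, {\it \'Etude de certaines fonctions m\'eromorphes born\'ees sur le cercle unit\'e. Application \`a un ensemble ferm\'e d'entiers alg\'ebriques,} Ann. Sci. \'Ecole Norm. Sup. 72 (1955), 69--92.

\bibitem{Friedgut} E. Friedgut, {\it Boolean functions with low average sensitivity depend on few coordinates,} Combinatorica 18 (1998), 27--35.

\bibitem{Hamidoune} Y. O. Hamidoune, {\it An isoperimetric method in additive theory,} J. Algebra 179 (1996), 622--630.

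\bibitem{IMPW} M. I. M. Ishak, M. J. Mossinghoff, C. Pinner, B. Wiles, {\it Lower bounds for heights in cyclotomic extensions,} J. Number Theory 130 (2010), 1408--1424.

\bibitem{KP} D. Kazhdan, A. Polishchuk, {\it Almost invariant subspaces and operators,} arXiv:2107.08085.

\bibitem{KKMPSU} S. Kudekar, S. Kumar, M. Mondelli, H. D. Pfister, E. \c{S}a\c{s}o\u{g}lu, R. Urbanke, {\it Reed--Muller codes achieve capacity on erasure channels,} IEEE Trans. Inform. Theory 63 (2017), 4298--4316.

\bibitem{Loxton} J. H. Loxton, {\it On the maximum modulus of cyclotomic integers,} Acta Arith. 22 (1972), 69--85.

\bibitem{ODonnell} R. O'Donnell, {\it Analysis of Boolean Functions,} Cambridge University Press, 2014.

\bibitem{Okazaki} M. Okazaki, {\it The Northcott number of $\Qab\setminus\mu$,} arXiv:2612.16317.

\bibitem{PR} A. Polishchuk, J. Ryan, {\it Almost invariant elements in modular lattices and subspaces,} arXiv:2612.00906.

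\bibitem{Schinzel} A. Schinzel, {\it On the product of the conjugates outside the unit circle of an algebraic number,} Acta Arith. 24 (1973), 385--399.

\bibitem{Schmidt} W. M. Schmidt, {\it On heights of algebraic subspaces and diophantine approximations,} Ann. of Math. 85 (1967), 430--472.

\bibitem{SZ} F. Stan, A. Zaharescu, {\it Weil numbers in finite extensions of $\Qab$: the Loxton--Kedlaya phenomenon,} with an appendix by K. S. Kedlaya, Trans. Amer. Math. Soc. 367 (2015), 4359--4376.

\end{thebibliography}

\end{document}
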